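\documentclass[12pt, reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}

\allowdisplaybreaks[1]

\title[Fourth moments of toral eigenfunctions]{Fourth moments of eigenfunctions on three-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $L^4$-norm of an $L^2$-normalized Laplace eigenfunction on a flat
three-dimensional torus grows more slowly than every positive power of the logarithm of the eigenvalue.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The $L^p$-norms of a Laplace eigenfunction measure how strongly it can concentrate, and on a flat torus
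they are expected to be very small. Let $\phi$ be an eigenfunction with eigenvalue $\lambda^2$ on $\T^d=\R^d/\Z^d$.
When $d=2$, Cooke \cite{Coo} and Zygmund \cite{Zyg} showed that $\|\phi\|_4\ll\|\phi\|_2$ uniformly in $\lambda$.
Bourgain \cite{Bou93, Bou13} conjectured that in every dimension $\|\phi\|_p\ll_p\|\phi\|_2$ whenever
$p<2d/(d-2)$. In dimension two this was recently proved for $p<6$ by Xie and Zhang \cite{XZ}, and then for all finite $p$
in \cite{T2} by means of Vojta's height inequality.

Here we consider the fourth moment in dimension three. This is the exponent at which the curvature of the sphere of
frequencies stops being enough. For $p<4$ a uniform bound follows from the lossless decoupling theorem of \cite{Dec},
which uses only curvature. For $p=4$ the divisor bound gives a loss of $\exp(O(\log\lambda/\log\log\lambda))$ on
$\T^3$, and the decoupling theorem of Bourgain and Demeter \cite{BD} gives a loss of $\lambda^{\epsilon}$ on any flat
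torus. After a linear change of variables, the frequencies of an eigenfunction on a flat torus are integer points on an
ellipsoid, and we state our result in that form.

\begin{theorem}\label{thm:main}
Let $\epsilon>0$ and $N\ge 3$. Let $f$ be a trigonometric polynomial on $\T^3$ whose frequencies lie in $[-N,N]^3$ and on an
ellipsoid, with arbitrary center and axes. Then
$$
\|f\|_4\le C(\epsilon)(\log N)^{\epsilon}\,\|f\|_2,
$$
where $C(\epsilon)$ depends only on $\epsilon$. In particular, on any fixed flat three-dimensional torus, every
eigenfunction with eigenvalue $\lambda^2\ge 4$ satisfies $\|\phi\|_4\ll_{\epsilon}(\log\lambda)^{\epsilon}\|\phi\|_2$.
\end{theorem}

For integer points on a paraboloid the best constant has order $(\log N)^{1/4}$, by Takaoka and Tzvetkov \cite{TT} and
Herr and Kwak \cite{HK}; see also Wei \cite{Wei}. Thus no argument that treats the ellipsoid and the paraboloid alike can
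give Theorem \ref{thm:main}. Taking equal coefficients, we find that any set $A$ of integer points of size at most $N$ on an
ellipsoid has additive energy $\ll_\epsilon |A|^2(\log N)^{\epsilon}$. For arbitrary real points Jing and Wu \cite{JW}
obtained the bound $O_\epsilon(|A|^{2+\epsilon})$.

The feature of the ellipsoid that we exploit is its center of symmetry. We split the frequencies into residue classes
modulo a prime $p$ of size at most a power of $\log N$. A single class can be combined with its reflection in the center,
and so its normalized fourth moment is at most $2/3$ of the largest possible one. On the other hand, we show that the
large values of $f$ are controlled by these classes with a constant close to $1$. Hence only values of size at most a
power of $\log N$ matter, and for those the result of \cite{Dec} suffices.

Several of the ingredients have appeared in related problems. Jing and Wu \cite{JW} bound energies by partitioning a
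surface and counting the cells that meet its intersection with a translate. The symmetry among the three ways of pairing
an additive quadruple on a sphere is central to the work of Foschi \cite{Fos}. Martingales formed from congruences on the
frequencies, together with truncation, are used by Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and by Xie and Zhang
\cite{XZ}, and the latter also use central symmetry in a recurrence for the energy of lattice circles. Averages over small
primes are the main tool of Lewko \cite{Lew} and Wei \cite{Wei}.

Theorem \ref{thm:main} falls short of Bourgain's conjecture at $p=4$, which asks for a bounded constant. What we prove is
the estimate \eqref{eq:reduction} below, and a uniform weak $L^4$ bound on ellipsoids would turn it into
$\|f\|_4\ll(\log\log N)^{1/4}\|f\|_2$. Our method cannot go further than that, because the frequencies might all be
congruent modulo every prime up to about $\log N$.

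\section{Preliminaries}

\noindent Write $e(t)=e^{2\pi i t}$. Unless indicated otherwise, integrals and norms are taken over $\T^3$, and implied
constants are absolute. For $\Lambda\ge1$ put
$$
B(\Lambda)=\sup_f\int_{|f|\le\Lambda}|f|^4,
$$
where $f$ runs over the trigonometric polynomials with $\|f\|_2\le1$ whose frequencies lie on some ellipsoid. The function
$B$ is non-decreasing, and $1\le B(\Lambda)\le\Lambda^2$.

The one deep result that we quote is the lossless decoupling theorem \cite{Dec}, for the unit sphere in $\R^3$. For
$0<\delta<1$, take the usual boundedly overlapping cover of the $\delta^2$-neighborhood of the sphere by boxes $\vartheta$ of
dimensions about $\delta\times\delta\times\delta^2$. The theorem states that for $2\le q<4$, and for Schwartz functions
$g_\vartheta$ with Fourier transform supported in $\vartheta$,
\begin{equation}\label{eq:dec}
\Big\|\sum_\vartheta g_\vartheta\Big\|_{L^q(\R^3)}\le C_q\Big(\sum_\vartheta\|g_\vartheta\|_{L^q(\R^3)}^2\Big)^{1/2},
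\end{equation}
with $C_q$ independent of $\delta$. It enters our argument only through the following consequence.

\begin{lemma}\label{lem:bulk}
For every $\epsilon>0$ we have $B(\Lambda)\ll_\epsilon\Lambda^{\epsilon}$.
\end{lemma}

\begin{proof}
Let $f$ have frequencies on an ellipsoid. After a modulation and a linear change of variables it becomes
$\sum_\xi a_\xi e(\xi\cdot y)$, with the $\xi$ on the unit sphere. For small $\delta$ these points lie in the interiors of
distinct boxes. Apply \eqref{eq:dec} to the functions $a_\xi e(\xi\cdot y)\beta(y/R)$, where $\beta\neq0$ is a Schwartz function with
compactly supported Fourier transform, and let $R\to\infty$. This gives $\|f\|_q\le C_q\|f\|_2$, and hence
$B(\Lambda)\le C_q^q\Lambda^{4-q}$ for every $2\le q<4$.
\end{proof}

When the frequencies lie on a curve, the argument of Cooke and Zygmund applies.

\begin{lemma}\label{lem:curve}
Suppose that the frequencies of $f$ lie on an ellipsoid, and are also zeros of a polynomial of degree at most $2$ which is not
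a multiple of the equation of the ellipsoid. Then $\|f\|_4\ll\|f\|_2$.
\end{lemma}

\begin{proof}
The common complex zeros of the two polynomials form at most four irreducible curves, each of degree at most $4$. By the
triangle inequality we may assume that the frequencies lie on one such curve $\Gamma$. If $\Gamma$ is a line then it has at
most one real point, since an ellipsoid contains no real line. Otherwise $\Gamma\ne\Gamma+u$ for $u\ne0$, and these two
curves share at most $16$ points. Each non-zero Fourier mode of $|f|^2$ then arises from at most $16$ pairs of frequencies,
and the Cauchy--Schwarz inequality gives $\|f\|_4^4\le17\|f\|_2^4$.
\end{proof}

By a \emph{plane} in $\F_p^3$ we always mean a two-dimensional linear subspace. We shall need a system of weights adapted to
a given distribution of mass. The next lemma is the optimality condition for a log-optimal portfolio (see
\cite[Chapter 16]{CT}).

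\begin{lemma}\label{lem:weights}
Let $X\subset\F_p^3$, and let $m_i$ $(i\in X)$ be positive numbers with sum at most $1$. There is a probability distribution
$\gamma$ on the planes $\Pi$ such that the numbers $\rho_i=\sum_{\Pi\ni i}\gamma_\Pi$ are positive, and
$$
\sum_{i\in X\cap\Pi}\frac{m_i}{\rho_i}\le1\qquad\text{for every plane }\Pi.
$$
\end{lemma}

\begin{proof}
Choose $\gamma$ to maximize $\sum_i m_i\log\rho_i$. The maximum is attained and is finite, so every $\rho_i$ is positive. Move
$\gamma$ linearly towards the point mass at $\Pi$. The derivative at the starting point is
$\sum_{i\in X\cap\Pi}m_i/\rho_i-\sum_{i\in X} m_i$, and this cannot be positive.
\end{proof}

Now let $M$ be a positive definite symmetric $3\times3$ integer matrix with determinant $\Delta$. Write
$\langle x,y\rangle=x^{t}My$ and $Q(x)=\langle x,x\rangle$. Let $n\ge1$ be such that
$$
S=\{x\in\Z^3:\ Q(x)=n\}
$$
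is non-empty. Let $K$ be the maximum of $\|f\|_4^4$ over all $f$ with frequencies in $S$ and $\|f\|_2=1$; it is finite because $S$
is finite. Given a prime $p$ and a set $Y\subset\F_p^3$, let $f_Y$ be the part of $f$ whose frequencies reduce modulo $p$ into
$Y$, and put $m(Y)=\|f_Y\|_2^2$. The following estimate is the heart of the paper.

\begin{lemma}\label{lem:main}
Put $\eta=10^{-3}$. Let $f$ have frequencies in $S$, non-negative Fourier coefficients, and $\|f\|_2\le1$. Let $p\nmid2n\Delta$
be a prime such that $m(\Pi)\le\eta$ for every plane $\Pi\subset\F_p^3$. Then
$$
\|f\|_4^4\le\tfrac56K+1+B(p^{2002}).
$$
\end{lemma}

\begin{proof}
For $i\in\F_p^3$ write $f_i=f_{\{i\}}$, $m_i=m(\{i\})$ and $F_i=|f_i|^2$. Let $X$ be the set of $i$ with $m_i>0$. The indices
$i,j,k,l$ will run over $X$, so that they satisfy $Q(i)=n\ne0$ in $\F_p$.

\smallskip
\emph{A single residue class.} Since $S=-S$ and $i\ne-i$, the function $f_i+\overline{f_i}$ has frequencies in $S$ and squared
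$L^2$-norm $2m_i$. Expand its fourth power. Every term has non-negative integral, because the coefficients are non-negative,
and so $6\|f_i\|_4^4\le K(2m_i)^2$. Thus
\begin{equation}\label{eq:class}
\|F_i\|_2^2\le\kappa m_i^2,\qquad\text{where }\kappa=\tfrac23K.
\end{equation}

Write each non-zero $w\in\Z^3$ as $p^sw'$ with $w'\not\equiv0\pmod p$, and attach to it the plane
$\Pi(w)=\{y\in\F_p^3:\langle y,w'\rangle=0\}$. Let $P_\Pi$ be the orthogonal projection of $L^2(\T^3)$ onto the frequencies
$w\ne0$ with $\Pi(w)=\Pi$. A non-zero frequency of $F_i$ has the form $w=x-y$, with $x,y\in S$ both congruent to $i$. From
$\langle x-y,x+y\rangle=0$ we obtain $\langle w',2i\rangle=0$ in $\F_p$, that is, $i\in\Pi(w)$. Therefore
$$
F_i-m_i=\sum_{\Pi\ni i}P_\Pi F_i.
$$
For any real numbers $\omega_i$, orthogonality, the Cauchy--Schwarz inequality and \eqref{eq:class} now give
\begin{equation}\label{eq:variance}
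\Big\|\sum_i\omega_i(F_i-m_i)\Big\|_2^2
\le\sum_\Pi\Big(\sum_{i\in\Pi}\omega_i^2m_i\Big)\Big(\sum_{i\in\Pi}\frac{\|P_\Pi F_i\|_2^2}{m_i}\Big)
\le\kappa\max_\Pi\sum_{i\in\Pi}\omega_i^2m_i.
\end{equation}

\smallskip
\emph{A stopping time.} Take $\rho_i$ from Lemma \ref{lem:weights}, and put $W=\sum_i\rho_i^{-1/2}F_i$. As $\rho_i\le1$, we have
$W\ge\sum_iF_i$. By \eqref{eq:variance} the variance of $W$ is at most $\kappa$. Since $p+1$ planes cover $\F_p^3$, the mean of $W$
is at most $(\sum_i m_i/\rho_i)^{1/2}\le\sqrt{p+1}\le p$.

For $s\ge1$ let $E_s$ denote the average over translations by $p^{-s}\Z^3/\Z^3$. It is the projection onto the frequencies in
$p^s\Z^3$. Note that $E_1F_i=F_i$, that $E_sW\le p^3E_{s+1}W$, and that $E_sW$ equals the mean of $W$ for large $s$. For
$0\le r\le1000$ let
$$
\Omega_r=\{\theta\in\T^3:\ E_sW(\theta)>p^{4r+1}\text{ for some }s\ge1\}.
$$
For $\theta\in\Omega_r$ let $\tau_r(\theta)$ be the largest such $s$, and put $\tau_r=1$ outside $\Omega_r$. Then
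$\tau_r\le\tau_{r-1}$. The set $\Omega_r\cap\{\tau_r=s\}$ is invariant under $p^{-s}\Z^3$, and the set $\{\tau_r>s\}$ is invariant
under $p^{-s-1}\Z^3$.

Put $W_r(\theta)=E_{\tau_r(\theta)}W(\theta)$. Then $W_r\le p^{4r+4}$ everywhere. Hence for $r\ge1$ we have
$W_r>p^{4r+1}\ge2W_{r-1}$ on $\Omega_r$. Further,
$$
W_r-W_{r-1}=\sum_{s\ge1}\one_{\{\tau_r\le s<\tau_{r-1}\}}\,(E_s-E_{s+1})W.
$$
The $s$-th term has frequencies in $p^s\Z^3\setminus p^{s+1}\Z^3$, so the terms are orthogonal. For fixed $s$, the indicator
functions belonging to different $r$ have disjoint supports. It follows that
$$
\sum_{r=1}^{1000}\int_{\Omega_r}W_r^2\le4\sum_{r=1}^{1000}\|W_r-W_{r-1}\|_2^2\le4\sum_{s\ge1}\|(E_s-E_{s+1})W\|_2^2\le4\kappa.
$$
Fix $1\le r\le1000$ for which
\begin{equation}\label{eq:stop}
\int_{\Omega_r}W_r^2\le4\eta\kappa,
\end{equation}
and write $\Omega=\Omega_r$ and $\tau=\tau_r$. Outside $\Omega$ we have $|f|^2\le p^3\sum_iF_i\le p^3W\le p^{4004}$, and so
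\begin{equation}\label{eq:outside}
\int_{\T^3\setminus\Omega}|f|^4\le B(p^{2002}).
\end{equation}

To treat $\Omega$, put $h_u=\sum_{i-j=u}f_i\overline{f_j}$ for $u\in\F_p^3$, so that $|f|^2=\sum_uh_u$. As $\Omega$ is invariant
under $p^{-1}\Z^3$, the frequencies of $\one_\Omega h_u$ are congruent to $u$. Therefore
\begin{equation}\label{eq:split}
\int_\Omega|f|^4=\sum_{u\in\F_p^3}\|\one_\Omega h_u\|_2^2.
\end{equation}
Call $u$ \emph{singular} if $Q(u)=0$ or $Q(u)=4n$, and \emph{regular} otherwise. Since $Q(i-j)=2n-2\langle i,j\rangle$, the
difference $i-j$ is regular exactly when the Gram determinant $n^2-\langle i,j\rangle^2$ is non-zero. In other words, it is
regular exactly when $i$ and $j$ span a plane $\Pi_{ij}$ on which $Q$ is non-degenerate.

\smallskip
\emph{The singular terms.} For these we discard the factor $\one_\Omega$. Taking $\omega_i=1$ in \eqref{eq:variance} gives
\begin{equation}\label{eq:zero}
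\|h_0\|_2^2\le1+\eta\kappa.
\end{equation}
Suppose that $u=i-j$ is singular and non-zero. Then either $i=-j=u/2$, or $i$ and $j$ span a degenerate plane, which contains
$u$. The degenerate planes are the $v^\perp$ with $v\ne0$ and $Q(v)=0$. A projective line meets a smooth conic in at most two
points, so each non-zero vector lies in at most two degenerate planes. Thus the Fourier coefficients of $h_u$ are majorized by
those of a sum of at most three functions: $f_{u/2}\overline{f_{-u/2}}$, and the part of $|f_\Pi|^2$ with frequencies congruent
to $u$, for each degenerate $\Pi\ni u$. By the definition of $K$,
\begin{align}
\sum_{\substack{u\ne0\\ \text{singular}}}\|h_u\|_2^2
&\le3\sum_i\|f_i\overline{f_{-i}}\|_2^2+3\sum_{\Pi\text{ degenerate}}\|f_\Pi\|_4^4\nonumber\\
&\le3K\sum_im_im_{-i}+3K\sum_{\Pi\text{ degenerate}}m(\Pi)^2\le9\eta K.\label{eq:singular}
\end{align}

\smallskip
\emph{The regular terms.} Write $F_i=Y_i+Z_i$, where $Y_i(\theta)=E_{\tau(\theta)}F_i(\theta)\ge0$. Then $Z_i$ vanishes outside
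$\Omega$. On $\Omega\cap\{\tau=s\}$ it equals $F_i-E_sF_i$, and so it is orthogonal there to every function invariant under
$p^{-s}\Z^3$. Consequently $\|Z_i\|_2^2\le\|F_i\|_2^2\le\kappa m_i^2$, and
$$
\int_\Omega F_iF_j=V_{ij}+\int Z_iZ_j,\qquad\text{where }V_{ij}=\int_\Omega Y_iY_j.
$$
Moreover
$$
Z_i=\sum_{s\ge1}\one_{\{\tau>s\}}\,(E_s-E_{s+1})F_i.
$$
The frequencies $w$ of $(E_s-E_{s+1})F_i$ lie in $p^s\Z^3\setminus p^{s+1}\Z^3$. Multiplication by $\one_{\{\tau>s\}}$ shifts them
by elements of $p^{s+1}\Z^3$, and this does not change $\Pi(w)$. Hence $Z_i=\sum_{\Pi\ni i}P_\Pi Z_i$. Putting
$z(i,\Pi)=\|P_\Pi Z_i\|_2$, we have
\begin{equation}\label{eq:z}
\sum_\Pi z(i,\Pi)^2\le\kappa m_i^2.
\end{equation}
If $i-j$ is regular then $\Pi_{ij}$ is the only plane containing both $i$ and $j$, and therefore
$|\int Z_iZ_j|\le z(i,\Pi_{ij})z(j,\Pi_{ij})$. Since $\|\one_\Omega h_u\|_2\le\sum_{i-j=u}(\int_\Omega F_iF_j)^{1/2}$, the triangle
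inequality yields
\begin{equation}\label{eq:regular}
\sum_{u\text{ regular}}\|\one_\Omega h_u\|_2^2\le\big(\sqrt{\Sigma_1}+\sqrt{\Sigma_2}\big)^2,
\end{equation}
where
$$
\Sigma_1=\sum_{u\text{ regular}}\Big(\sum_{i-j=u}\sqrt{V_{ij}}\Big)^2,\qquad
\Sigma_2=\sum_{u\text{ regular}}\Big(\sum_{i-j=u}\sqrt{z(i,\Pi_{ij})z(j,\Pi_{ij})}\Big)^2.
$$

We first bound $\Sigma_1$. Let $u$ be regular. If $i-j=u$, then $i-u/2$ lies in $u^\perp$ and $Q(i-u/2)=n-Q(u)/4\ne0$. So the
possible $i$ lie on a smooth conic inside the affine plane $u/2+u^\perp$, which misses the origin. A plane $\Pi$ contains at
most two points of this conic, and hence $\sum_{i-j=u}\rho_i\le2$. Replacing $u$ by $-u$ gives $\sum_{i-j=u}\rho_j\le2$, and so
$\sum_{i-j=u}\sqrt{\rho_i\rho_j}\le2$. By the Cauchy--Schwarz inequality and \eqref{eq:stop},
\begin{equation}\label{eq:sigma1}
\Sigma_1\le2\sum_{i,j}\frac{V_{ij}}{\sqrt{\rho_i\rho_j}}=2\int_\Omega W_r^2\le8\eta\kappa.
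\end{equation}

In $\Sigma_2$ we cannot afford to lose a factor $2$. Opening the square, we have
$$
\Sigma_2=\sum_{i-j=k-l\text{ regular}}\sqrt{z(i,\Pi_{ij})\,z(j,\Pi_{ij})\,z(k,\Pi_{kl})\,z(l,\Pi_{kl})}.
$$
We group the terms according to $v=i+l=j+k$. If $v=0$ then $l=-i$, $k=-j$ and $\Pi_{kl}=\Pi_{ij}$. By the Cauchy--Schwarz
inequality and \eqref{eq:z}, these terms contribute at most
$$
\sum_\Pi\Big(\sum_{i\in\Pi}z(i,\Pi)\Big)^2\le\sum_\Pi m(\Pi)\sum_{i\in\Pi}\frac{z(i,\Pi)^2}{m_i}\le\eta\kappa.
$$
For $v\ne0$ we use the inequality of arithmetic and geometric means, and the symmetry $(i,j,k,l)\mapsto(k,l,i,j)$. These terms
then contribute at most
\begin{equation}\label{eq:diagonal}
\sum_{i+l\ne0}\ \sum_{\substack{j+k=i+l\\ i-j\text{ regular}}}z(i,\Pi_{ij})\,z(l,\Pi_{kl}).
\end{equation}
Fix $i$ and $l$. We claim that in the inner sum the plane $\Pi_{ij}$ determines $j$. Since $Q(v-i)=Q(v-j)=n$, both $i$ and $j$ lie
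in the affine plane $H=\{y:2\langle y,v\rangle=Q(v)\}$. If $Q(v)$ were zero then $\Pi_{ij}=v^\perp$ would be degenerate. So $H$
misses the origin, and $\Pi_{ij}\cap H$ is the line through $i$ and $j$. As $Q(i-j)\ne0$, the only solutions of $Q(y)=n$ on this
line are $i$ and $j$, which proves the claim. In the same way $\Pi_{kl}$ determines $k$. By the Cauchy--Schwarz inequality and
\eqref{eq:z}, the inner sum in \eqref{eq:diagonal} is therefore at most $\kappa m_im_l$. We conclude that
\begin{equation}\label{eq:sigma2}
\Sigma_2\le(1+\eta)\kappa.
\end{equation}

Insert \eqref{eq:zero}, \eqref{eq:singular}, \eqref{eq:regular}, \eqref{eq:sigma1} and \eqref{eq:sigma2} into \eqref{eq:split}.
With $\kappa=2K/3$ and $\eta=10^{-3}$ we find that
$$
\int_\Omega|f|^4\le1+\eta\kappa+9\eta K+\big(\sqrt{8\eta}+\sqrt{1+\eta}\big)^2\kappa\le1+\tfrac56K.
$$
Together with \eqref{eq:outside}, this proves the lemma.
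\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\noindent We shall show, without using Lemma \ref{lem:bulk}, that there is an absolute constant $C$ such that every $f$ as in the
theorem satisfies
\begin{equation}\label{eq:reduction}
\|f\|_4^4\ll B\big((\log N)^{C}\big)\,\|f\|_2^4.
\end{equation}

We begin by passing to an integral ellipsoid centered at the origin. Consider the real polynomials of degree at most $2$ that
vanish at all the frequencies of $f$. If they form a space of dimension at least $2$, then \eqref{eq:reduction} follows from Lemma
\ref{lem:curve}. Otherwise this space is spanned by the equation of the ellipsoid. By Cramer's rule the equation may then be
written as $x^tMx+2b\cdot x+c=0$, where $M$ is symmetric and positive definite, and $M$, $b$, $c$ have integer entries of size
$N^{O(1)}$. Put $\Delta=\det M$. The map $x\mapsto\Delta(x+M^{-1}b)$ sends the frequencies of $f$ into
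$$
S=\{y\in\Z^3:\ y^tMy=n\},\qquad n=\Delta^2(b^tM^{-1}b-c).
$$
It replaces $f(\theta)$ by a modulation of $f(\Delta\theta)$, which has the same norms. The positive integers $n$ and $\Delta$ are
at most $N^{O(1)}$. So are the coordinates of the points of $S$, since $\Delta\ge1$ forces the eigenvalues of $M$ to be at least
$N^{-O(1)}$. It now suffices to bound the constant $K$ attached to $S$.

Choose $g_0$ with frequencies in $S$ such that $\|g_0\|_2=1$ and $\|g_0\|_4^4=K$. Replacing the coefficients by their absolute
values does not decrease the fourth moment, so we may suppose that they are non-negative. By the mass of a set of frequencies we
mean the sum of the squares of their coefficients. Put $\mu=\eta^3/3$, with $\eta=10^{-3}$ as before. If some two-dimensional
subspace of $\R^3$ has mass greater than $\mu$, delete the frequencies in it, and repeat. This stops after at most $1/\mu$ steps.
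By Lemma \ref{lem:curve} each deleted part has $L^4$-norm $O(1)$. We are left with a function
$g(\theta)=\sum_{x\in S}a_xe(x\cdot\theta)$, with $a_x\ge0$ and $\|g\|_2\le1$, which gives mass at most $\mu$ to every
two-dimensional subspace and satisfies
\begin{equation}\label{eq:almost}
K^{1/4}\le\|g\|_4+O(1).
\end{equation}

Next we choose the prime. Give a triple $(x,y,z)\in S^3$ the weight $a_x^2a_y^2a_z^2$. If $\det(x,y,z)=0$, then either $y$ is a
multiple of $x$, or $z$ lies in the two-dimensional space spanned by $x$ and $y$. Such triples have total weight at most $2\mu$.
Each non-zero determinant has $O(\log N)$ prime factors, and so does $2n\Delta$. Average over the primes $p\le C_0(\log N)^2$ that
do not divide $2n\Delta$, where $C_0$ is a sufficiently large absolute constant. We find such a prime for which the triples whose
determinant is a non-zero multiple of $p$ have total weight at most $\mu$. Any three frequencies that reduce into a plane
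$\Pi\subset\F_p^3$ have determinant divisible by $p$. Hence the masses of $g$ satisfy $m(\Pi)^3\le3\mu=\eta^3$ for every $\Pi$.

Thus Lemma \ref{lem:main} applies to $g$ and $p$. Combining it with \eqref{eq:almost}, and recalling that $B\ge1$, we obtain
$$
K^{1/4}\le(5/6)^{1/4}K^{1/4}+O\big(B(p^{2002})^{1/4}\big).
$$
Since $K$ is finite, it follows that $K\ll B(p^{2002})$. As $p\le C_0(\log N)^2$ and $\log N\ge\log3>1$, this proves
\eqref{eq:reduction}. The first assertion of the theorem now follows from Lemma \ref{lem:bulk}. For the second, choose a basis of
the dual lattice of the torus. In this basis the frequencies of $\phi$ are integer points of size $O(\lambda)$ on an ellipsoid,
and the first assertion applies.

\begin{thebibliography}{99}

\bibitem{Bou93} J.~Bourgain, Eigenfunction bounds for the Laplacian on the $n$-torus,
\emph{Internat. Math. Res. Notices} (1993), no.~3, 61--66.

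\bibitem{Bou13} J.~Bourgain, Moment inequalities for trigonometric polynomials with spectrum in curved hypersurfaces,
\emph{Israel J. Math.} \textbf{193} (2013), 441--458.

\bibitem{BD} J.~Bourgain and C.~Demeter, The proof of the $\ell^2$ decoupling conjecture,
\emph{Ann. of Math. (2)} \textbf{182} (2015), 351--389.

\bibitem{Coo} R.~Cooke, A Cantor--Lebesgue theorem in two dimensions,
\emph{Proc. Amer. Math. Soc.} \textbf{30} (1971), 547--550.

\bibitem{CT} T.~M.~Cover and J.~A.~Thomas, \emph{Elements of information theory}, 2nd ed., Wiley, 2006.

\bibitem{DFGGL} Y.~Deng, C.~Fan, S.~Guo, Z.~Guo and Y.~Luo, Sharp Strichartz estimates on the one-dimensional torus,
arXiv:2609.18670.

\bibitem{Fos} D.~Foschi, Global maximizers for the sphere adjoint Fourier restriction inequality,
\emph{J. Funct. Anal.} \textbf{268} (2015), 690--702.

\bibitem{HK} S.~Herr and B.~Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$,
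\emph{Forum Math. Pi} \textbf{12} (2024), e14.

\bibitem{JW} Y.~Jing and S.~Wu, Near diagonal additive energy bound for points on algebraic surfaces, arXiv:2608.14467.

\bibitem{Lew} M.~Lewko, The $\Lambda(4)$ constant of the squares, arXiv:2612.14190.

\bibitem{TT} H.~Takaoka and N.~Tzvetkov, On 2D nonlinear Schr\"odinger equations with data on $\R\times\T$,
\emph{J. Funct. Anal.} \textbf{182} (2001), 427--442.

\bibitem{Wei} L.~Wei, Sharp endpoint Strichartz estimates on the torus from a single subcritical estimate, arXiv:2612.43362.

\bibitem{XZ} G.~Xie and C.~Zhang, Sharp bounds for toral eigenfunctions and threefold additive energy on circles,
arXiv:2610.37423.

\bibitem{Zyg} A.~Zygmund, On Fourier coefficients and transforms of functions of two variables,
\emph{Studia Math.} \textbf{50} (1974), 189--201.

\bibitem{T2} \emph{Bourgain's conjecture for the two-torus via Vojta's height inequality}, preprint, arXiv:2612.21341.

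\bibitem{Dec} \emph{Lossless subcritical decoupling for positively curved hypersurfaces}, preprint, arXiv:2612.48329.

\end{thebibliography}

\end{document}
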